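\documentclass[a4paper,11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{{\mathbb R}}
\newcommand{\sph}{{\mathbb S}^2}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\area}{\operatorname{area}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{example}[theorem]{Example}

\begin{document}

\title{Almost bi-Lipschitz uniformization of metric spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We characterize the metric two-spheres that admit a parametrization by the round sphere which is bi-H\"older with every exponent below one. The conditions are a covering estimate and a local contractibility estimate. In particular, every Ahlfors $2$-regular, linearly locally contractible sphere has such a parametrization, although by examples of Laakso and Bishop it may have no bi-Lipschitz parametrization. The method also applies to fractal spheres of dimension less than three, including spheres that are not quasisymmetric to the round one.
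\end{abstract}
\maketitle

\tableofcontents

\section{Introduction}

\subsection{Background}

The uniformization problem asks which metric surfaces can be mapped onto a standard surface by a homeomorphism of controlled distortion. For maps that control \emph{shapes} there is now a well developed theory. Bonk and Kleiner \cite{BK} proved that an Ahlfors $2$-regular metric sphere is quasisymmetric (QS) to $\sph$ precisely when it is linearly locally contractible. Rajala \cite{Ra} characterized the metric planes and spheres of locally finite area that have quasiconformal parametrizations, and deduced the Bonk--Kleiner theorem from this characterization. Further approaches and extensions are given in \cite{LW}, \cite{MW} and \cite{NR}.

Much less is known about maps that control \emph{distances}. Heinonen and Semmes \cite[Question 4]{HS} asked whether every Ahlfors $2$-regular, linearly locally contractible sphere is bi-Lipschitz equivalent to $\sph$. Laakso \cite{La} showed that the answer is negative, and Bishop \cite{Bi} constructed surfaces in $\R^3$ with the same defect. The problem of recognizing bi-Lipschitz planes is closely tied to the quasiconformal Jacobian problem of David and Semmes, see \cite{DS}, \cite{BHS} and the recent survey \cite{DPT}. The known sufficient conditions involve some form of curvature or flatness, cf.\ \cite{BL}, \cite{MS}, \cite{To}.

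It is natural to ask how serious the failure is. The QS maps of Bonk and Kleiner are bi-H\"older, but their exponents deteriorate with the constants of the space. Exponents close to one are provided by the theorems of Reifenberg \cite{Re} and of Cheeger and Colding \cite{CC}, which require the space to be close to Euclidean at every small scale. In the flat setting of prescribed Jacobians and separated nets, bi-Lipschitz solutions can fail to exist (\cite{BuK}, \cite{Mc}), and bi-H\"older substitutes were constructed by Rivi\`ere and Ye \cite{RY} and by McMullen \cite{Mc}.

We show that the bi-Lipschitz uniformization problem for spheres has a complete answer once an arbitrarily small loss in the exponent is allowed. The two evident necessary conditions are then sufficient. No flatness is assumed, and the surface need not have finite area or a QS parametrization. Thus the obstructions found by Laakso and Bishop, and all other obstructions in the Bonk--Kleiner class, grow more slowly than any power of the scale. The corresponding statement in higher dimensions is false.

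\subsection{Definitions}

Throughout, $X=(X,d)$ is a metric space homeomorphic to $\sph$, normalized so that $\diam X=1$. Balls are open.

\begin{definition}
A homeomorphism $f$ between compact metric spaces is \emph{$\alpha$-bi-H\"older} if $f$ and $f^{-1}$ are $\alpha$-H\"older continuous. It is \emph{almost bi-Lipschitz} if it is $\alpha$-bi-H\"older for every $\alpha<1$.
\end{definition}

\begin{definition}\label{conditions}
We say that $X$ is \emph{almost linearly locally contractible} if for every $\epsilon>0$ there is $C_\epsilon\geq 1$ such that
\begin{equation}\label{contr}
B(x,r)\text{ is contractible in }B(x,C_\epsilon r^{1-\epsilon})\quad\text{for all }x\in X,\ 0<r<1/2.
\end{equation}
We say that $X$ has \emph{quasi-Assouad dimension at most $Q$} if for every $\epsilon>0$ there is $C_\epsilon\geq 1$ such that, whenever $0<r\leq R\leq 1$,
\begin{equation}\label{cover}
\text{every ball of radius $R$ is covered by $C_\epsilon r^{-\epsilon}(R/r)^Q$ balls of radius $r$.}
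\end{equation}
\end{definition}

This dimension was introduced, in an equivalent form, by L\"u and Xi \cite{LX}, who call almost bi-Lipschitz maps quasi-Lipschitz. Condition \eqref{contr} with $\epsilon=0$ is \emph{linear local contractibility}. If $X$ is \emph{Ahlfors $Q$-regular}, meaning that the Hausdorff $Q$-measure of $B(x,r)$ is comparable to $r^Q$ for $r\leq 1$, then \eqref{cover} holds with $\epsilon=0$.

\subsection{Main results}

\begin{theorem}\label{main}
The following conditions are equivalent.
\begin{itemize}
\item[(i)] There is an almost bi-Lipschitz homeomorphism $f:X\to\sph$.
\item[(ii)] For every $\alpha<1$ there is an $\alpha$-bi-H\"older homeomorphism $X\to\sph$.
\item[(iii)] $X$ is almost linearly locally contractible and has quasi-Assouad dimension at most $2$.
\end{itemize}
\end{theorem}

The substance of the theorem is that (iii) implies (i). For the spheres considered by Bonk and Kleiner the proof gives an explicit bound.

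\begin{theorem}\label{regular}
Suppose $X$ is Ahlfors $2$-regular and linearly locally contractible. Then there are a homeomorphism $f:X\to\sph$ and $C\geq 1$ such that
\[
e^{-C\sqrt{u\log u}}\leq\frac{|f(x)-f(y)|}{d(x,y)}\leq e^{C\sqrt{u\log u}},\qquad u=2+\log\frac1{d(x,y)},
\]
for all distinct $x,y\in X$.
\end{theorem}

The theorem applies, for instance, to the metric defined by any strong $A_\infty$-weight on $\sph$. Our construction also works above dimension two.

\begin{theorem}\label{fractal}
Let $2\leq Q<3$. Suppose $X$ is almost linearly locally contractible and has quasi-Assouad dimension at most $Q$. Then there is a homeomorphism $f:X\to\sph$ such that $f$ is $\alpha$-H\"older for every $\alpha<1$ and $f^{-1}$ is $\gamma$-H\"older for every $\gamma<3-Q$.
\end{theorem}

The number $3-Q$ is optimal to first order as $Q\to2$, see Example \ref{rug}. Recall that the \emph{Ahlfors regular conformal dimension} of a space is the infimum of the dimensions of the Ahlfors regular spaces QS to it. By \cite{BK}, a linearly locally contractible sphere is QS to $\sph$ if this infimum equals $2$ and is attained. Without attainment we get the following.

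\begin{corollary}\label{confdim}
Suppose $X$ is linearly locally contractible and has Ahlfors regular conformal dimension $Q<3$. For every $\gamma<3-Q$ there are a homeomorphism $f:X\to\sph$ and $C\geq1$ such that
\[
|f(x)-f(y)|\leq C|f(x)-f(z)|^{\gamma}\quad\text{whenever}\quad d(x,y)\leq d(x,z).
\]
In particular, if $Q=2$ then every $\gamma<1$ is possible.
\end{corollary}

\subsection{Organization of the paper}

Section \ref{examples} contains examples showing the scope and the limits of the results.

The proofs occupy Sections \ref{triang}--\ref{proofs}. We construct a map that is almost Lipschitz and does not concentrate mass. The second property gives the lower bound for distances, because an arc joining two distant points carries a definite mass in a neighborhood. The map is built along a rapidly decreasing sequence of scales. The point is that the loss at each step does not depend on the ratio of the two scales.

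In Section \ref{triang} we triangulate $X$ at a given scale, and in Section \ref{drawings} we collect facts on straight-line drawings. In Sections \ref{trees} and \ref{scales} we combine minimal trees with Tutte's embedding theorem to map a fine triangulation onto a coarse one with the correct Lipschitz constant. This map may concentrate mass badly. It is corrected in two steps. In Section \ref{tilings} we redraw the coarse triangulation by means of a tiling with rectangles of equal area, so that every ball at the next scale receives mass from the coarse triangles in the right proportion. In Section \ref{random} we perturb the fine triangulation at random, so that these contributions are close to their mean. The iteration is carried out in Section \ref{proofs}. Section \ref{remarks} lists some open questions.

\section{Examples}\label{examples}

\begin{example}
Theorem \ref{regular} does not hold with a bi-Lipschitz map. Laakso's sphere \cite{La} satisfies its hypotheses and has no bi-Lipschitz embedding into any uniformly convex Banach space.
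\end{example}

\begin{example}
Cut a vertical slit of relative length $1/2$ in the middle of every dyadic subsquare of $[0,1]^2$. Glue a square pillowcase of matching size into each slit, and close up the outer boundary with a square. The resulting sphere is doubling and linearly locally contractible, but it is not QS to $\sph$; see \cite{HL}, and also \cite[Section 3]{Ro}. Each generation of pillowcases contributes the same area, so the total area is infinite. Counting generation by generation, we see that a ball of radius $R$ is covered by $C(R/r)^2\log(2R/r)$ balls of radius $r$. By Theorem \ref{main}, this sphere is almost bi-Lipschitz equivalent to $\sph$.
\end{example}

\begin{example}\label{rug}
Let $Q\geq2$, equip $[0,1]^2$ with the metric $|x-x'|+|y-y'|^{1/(Q-1)}$, and double it along the boundary. This version of Rickman's rug is an Ahlfors $Q$-regular, linearly locally contractible sphere. It contains about $r^{1-Q}$ horizontal segments at mutual distances at least $r$. If $f$ is a homeomorphism onto $\sph$ with $\gamma$-H\"older inverse, the images of the segments have diameters at least $c$ and mutual distances at least $cr^{1/\gamma}$. Comparing areas gives $\gamma\leq 1/(Q-1)$. This bound exceeds $3-Q$ by $(Q-2)^2/(Q-1)$.
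\end{example}

\begin{example}
The double suspension of a non-simply connected homology $3$-sphere is a polyhedral $5$-sphere, hence Ahlfors $5$-regular and linearly locally contractible. The complement of the suspension circle is not simply connected. As observed by Siebenmann and Sullivan \cite{SS}, the image of this circle under a homeomorphism onto $\mathbb S^5$ must then have Hausdorff dimension at least $3$. So no such homeomorphism is H\"older with exponent above $1/3$. Related examples in dimension three are due to Semmes \cite{Se}.
\end{example}

\section{Existence of triangulations}\label{triang}

From now on we assume \eqref{contr} and \eqref{cover}, with the same constants $C_\epsilon$ and with $2\leq Q<3$. Set
\begin{equation}\label{gauge}
L(u)=\inf_\epsilon\,(\log C_\epsilon+\epsilon u)+2\log(1+u),\qquad \lambda(r)=e^{L(\log(1/r))}.
\end{equation}
The function $L$ is increasing and concave on $[0,\infty)$, and $L(u)/u\to0$. Conditions \eqref{contr} and \eqref{cover} hold with $\lambda(r)$ in place of $C_\epsilon r^{-\epsilon}$.

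The letters $c$ and $C$ denote absolute constants unless otherwise stated. We write
\[
A\lesssim B\quad\text{if}\quad A\leq\lambda^cB.
\]
In statements about a scale $r$ we take $\lambda=\lambda(r)$, and we assume that $r$ is small. In particular $\lambda$ is large, and $\lambda^cr$ is small for each of the finitely many exponents $c$ that occur. In other statements $\lambda$ is just a large number. The exponents in a conclusion may depend on the exponents in the hypotheses.

Two consequences of our assumptions will be used repeatedly.
\begin{itemize}
\item[(A)] A ball of radius $\lesssim r$ is covered by $\lesssim1$ balls of radius $r$, and it is contractible in a concentric ball of radius $\lesssim r$.
\item[(B)] Let $r\leq\rho<1/2$, and let $K\subset B(x,\rho)$ be a subcomplex of a triangulation of $X$. Then $X\setminus B(x,\lambda\rho)$ lies in one component of $X\setminus K$.
\end{itemize}
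For (B), notice that if $K$ separates $p$ from $q$, then it contains a cycle that is not contractible in $X\setminus\{p,q\}$.

A \emph{triangulation} $T$ of a surface is a finite simplicial complex together with a homeomorphism from its realization $|T|$ onto the surface. We give every triangle the geometry of a unit equilateral triangle. This defines a path metric $\varrho_T$ and an area measure on the surface. The graph distance between vertices is denoted by $\dist_T$. A \emph{segment} in a polyhedral surface is a straight segment contained in one face. Recall that two barycentric subdivisions turn the cell structure defined by a connected graph in a sphere into a triangulation.

\begin{definition}
A triangulation of $X$ has \emph{scale $r$}, with exponent $c$, if its triangles have $d$-diameter at most $\lambda^cr$ and every ball of radius $r$ meets at most $\lambda^c$ triangles.
\end{definition}

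The degrees of such a triangulation $T$ are at most $\lambda^c$. By (A), we have $d(x,y)\lesssim r$ if and only if $\varrho_T(x,y)\lesssim1$. Similar triangulations appear in \cite{BK}. We give a proof because we need polynomial dependence on $\lambda$.

\begin{lemma}\label{exist}
$X$ has a triangulation of scale $r$, with an absolute exponent.
\end{lemma}

\begin{proof}
Take a triangulation $T$ with triangles of diameter at most $r$, and a maximal $r$-separated set $\{p_i\}$. Let $A_i$ be the union of the triangles meeting the path component of $p_i$ in $B(p_i,\lambda r)$. The $A_i$ are connected subcomplexes of diameter $\lesssim r$ that cover $X$. Color them with $\lesssim1$ colors so that sets of the same color are disjoint.

We build a spanning forest of $T$, treating the $A_i$ in the order of their colors. If no vertex of $A_i$ has been used, we start a new tree spanning $A_i$. Otherwise we enlarge the existing trees by edges of $A_i$, without joining them, until they contain all vertices of $A_i$. By induction on the color, every tree stays within distance $\lesssim r$ of the set that started it. So the trees have diameter $\lesssim r$, and a ball of radius $\lesssim r$ meets $\lesssim1$ of them.

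The edges dual to the edges outside the forest form a graph whose faces are open disks, one around each tree. Remove leaves repeatedly and suppress the vertices of degree two. We get a connected cubic multigraph $\Gamma$ whose faces have diameter $\lesssim r$, and a ball of radius $\lesssim r$ meets $\lesssim1$ faces.

It remains to show that a ball $B$ of radius $r$ meets $\lesssim1$ edges of $\Gamma$, since then the second barycentric subdivision has scale $r$. Let $\Gamma'$ be the union of the boundaries of the faces whose closures meet $B$. By (B), all components of $X\setminus\Gamma'$ but one lie in a ball of radius $\lesssim r$. Each contains a face of $\Gamma$, so there are $\lesssim1$ of them. All degrees in $\Gamma'$ are at least two, so by Euler's formula $\Gamma'$ has $\lesssim1$ vertices of degree three. Both endpoints of an edge meeting $B$ are such vertices.
\end{proof}

\section{Straight-line drawings}\label{drawings}

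A \emph{chord} of a triangulated disk is an interior edge with both endpoints on the boundary. A barycentric subdivision has no chords. We use Tutte's theorem \cite{Tu} in the following form, due to Floater \cite{Fl}.

\begin{theorem}\label{tutte}
Let $D$ be a triangulated disk without chords and $P\subset\R^2$ a convex polygon. Suppose $\phi:D\to\R^2$ is affine on every triangle and maps $\partial D$ homeomorphically onto $\partial P$. If the image of every interior vertex is a convex combination, with positive coefficients, of the images of its neighbors, then $\phi$ is a homeomorphism onto $P$.
\end{theorem}

The next lemma is a discrete counterpart of the injectivity theorem for $p$-harmonic maps in \cite{AS}, applied with large $p$.

\begin{lemma}\label{liptutte}
Let $D$ and $P$ be as above, and let $\phi:\partial D\to\partial P$ be a homeomorphism that is affine on edges. Suppose $|\phi(x)-\phi(y)|\leq a\dist_D(x,y)$ for all boundary vertices $x,y$. Then $\phi$ extends to a homeomorphism $D\to P$ that is affine on triangles and maps every edge to a segment of length at most $2a$.
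\end{lemma}

\begin{proof}
Extending each coordinate separately gives an extension to the vertices with edge lengths at most $\sqrt2a$. Among all extensions, minimize
\[
\sum_{xy}\big(a^2+|\phi(x)-\phi(y)|^2\big)^p,
\]
where the sum is over the edges. If there are $n$ edges and $p\geq1$ satisfies $3n^{1/p}\leq5$, the minimizer has edge lengths at most $2a$. Its Euler--Lagrange equation expresses the image of each interior vertex as a convex combination of the images of its neighbors, with positive coefficients. Now apply Theorem \ref{tutte}.
\end{proof}

\begin{lemma}\label{redraw}
Let $\Gamma$ be a finite graph embedded in a closed disk $D$, and let $P$ be a convex polygon. Every homeomorphism $\partial D\to\partial P$ extends to a homeomorphism $D\to P$ that maps each edge of $\Gamma$ whose interior avoids $\partial D$ to a union of at most four segments.
\end{lemma}

\begin{proof}
Add $\partial D$ to the graph, with the preimages of the corners as vertices, and add edges to make the graph connected. Apply Theorem \ref{tutte}, with equal coefficients, to the second barycentric subdivision. Then define the homeomorphism cell by cell.
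\end{proof}

\begin{lemma}\label{overlay}
Let $T$ and $U$ be triangulations of a sphere. Suppose every cell of $T$ is a union of $\lesssim1$ cells of $U$. Then there is a homeomorphism $|U|\to|T|$, with bi-Lipschitz constant $\lesssim1$, that maps every cell of $T$ onto itself.
\end{lemma}

\begin{proof}
On an edge of $T$, map the edges of $U$ affinely to segments of equal length. A triangle of $T$ is a disk triangulated by $U$. Its barycentric subdivision has $n\lesssim1$ vertices and no chords, so it is $3$-connected. By \cite{CK}, it has a straight-line drawing with vertices in an $n\times n$ integer grid and with convex outer boundary. The triangles of the drawing have area at least $1/2$ and sides at most $2n$. So we get a map with bi-Lipschitz constant $\lesssim1$ onto a convex polygon of inradius $\gtrsim1$ and diameter $\lesssim1$. Compose it with the radial extension of the required boundary map.
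\end{proof}

\section{Minimal trees}\label{trees}

To apply Lemma \ref{liptutte} we must cut a triangulation into disks whose boundaries have no shortcuts. In this section $T$ is a triangulation of a sphere $X$ with at most $e^\lambda$ edges, and $m\geq\lambda^c$ for a large enough exponent $c$. All distances in $X$ are measured by $\dist_T$.

\begin{definition}
An \emph{$m$-frame} consists of two families of connected subcomplexes of $T$, called \emph{islands} and \emph{links}, with the following properties. Distinct islands are at distance at least $m$, and so are distinct links. An island and a link either meet or are at distance at least $m$. Every link meets $\lesssim1$ islands.
\end{definition}

Fix an $m$-frame. For each link $E$ that meets an island, contract every island meeting $E$ to a vertex, and give each remaining edge $e$ of $T$ the weight
\[
w_E(e)=\exp\big(10\lambda\dist_T(e,E)/m\big).
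\]
Let $S_E$ be a tree of least total weight containing the contracted islands. The link itself provides a competitor of weight at most $e^\lambda$. Hence the edges of $S_E$ lie within distance $m/5$ of $E$. In particular, $S_E$ meets no other islands, and different trees meet only at islands.

The leaves of $S_E$ are islands. So $S_E$ is a union of at most $q\lesssim1$ \emph{branches}, that is, maximal paths whose interior vertices have degree two and are not islands. Here $q\geq1$ is chosen independently of $E$. Let $G\subset X$ be the union of the edges of all $S_E$ and of a spanning tree of each island. Let $\overline G$ be the graph obtained from $G$ by contracting these spanning trees.

\begin{lemma}\label{chordarc}
Let $x,y$ be vertices of $G$ with $j=\dist_T(x,y)\leq m/(200\lambda q^2)$. Then $x$ and $y$ are joined in $\overline G$ by a path with at most $4qj$ edges.
\end{lemma}

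\begin{proof}
If both vertices lie in islands, they lie in the same island. So we may assume that $j\geq1$ and that $x$ is a vertex of some $S_E$ outside the islands. By the separation properties of the frame, $y$ also represents a vertex of $S_E$. Let $\gamma$ be the path in $S_E$ from $x$ to $y$.

Within distance $5qj$ of $x$, the weights $w_E$ lie between $w$ and $2w$ for some $w$. A shortest path from $x$ to $y$ in $T$ therefore has weight at most $2jw$. We may delete from $S_E$ any subpath of $\gamma$ contained in one branch, and reconnect the two remaining parts by this shortest path. By minimality, every such subpath has weight at most $2jw$.

Follow $\gamma$ from $x$ until it reaches $y$ or an island. This takes at most $2qj$ steps. Otherwise the first $2qj+1$ edges would contain a subpath of one branch with more than $2j$ edges, each of weight at least $w$. The same holds starting from $y$. If the two walks end at islands, these islands are at distance less than $m$, so they coincide. In all cases the two walks cover $\gamma$.
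\end{proof}

Call a branch \emph{long} if it has at least $m/q$ edges. Every path in $\overline G$ between distinct islands contains a long branch, and every cycle passes through at least two islands. Contracting all branches that are not long, we therefore get a plane multigraph $H$ without loops. Its edges are the long branches. Its vertices are represented by disjoint subtrees of $G$, each meeting at most one island.

Let $Z$ be a block of $H$ containing a cycle. Every face of $Z$ is bounded by a cycle. The barycentric subdivision $Z'$ of this cell structure is a triangulated sphere. The \emph{regions} of $Z$ are the components of the complement in $X$ of the trees and branches that represent $Z$. They correspond to the faces of $Z$.

\begin{proposition}\label{draw}
Suppose the degrees of $Z$ and the numbers of sides of its faces are at most $\Delta\lesssim1$. Then there is a homeomorphism $\pi:X\to|Z'|$ such that
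\begin{itemize}
\item[(i)] the image of every triangle of $T$ has diameter $\lesssim1/m$;
\item[(ii)] the image of every edge of $T$ consists of at most $C\Delta^2$ segments;
\item[(iii)] the preimage of a closed face of $Z$ lies in the union of the closed regions corresponding to the faces that meet it.
\end{itemize}
\end{proposition}

\begin{proof}
Identify each face of $Z$ with $k$ sides simplicially with a regular $2k$-gon $P$ of unit side. Map the tree representing a vertex $v$ to $v$. On a long branch, collapse the first and last edges to the endpoints and map a middle vertex to the midpoint of the corresponding edge of $Z$. Extend with constant speed on the two halves. Every edge of $T$ in the branch then has an image of length $\lesssim1/m$.

Cutting $X$ along the trees and branches turns each region into a closed disk $D$ made of triangles of $T$. We have defined a weakly monotone map $\phi:\partial D\to\partial P$ of degree one. We claim that
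\begin{equation}\label{bdry}
|\phi(x)-\phi(y)|\lesssim \dist_D(x,y)/m
\end{equation}
for boundary vertices $x,y$. Let $j=\dist_T(x,y)\leq\dist_D(x,y)$. If $j$ exceeds the bound in Lemma \ref{chordarc}, the claim follows from $\diam P\lesssim1$. Otherwise that lemma gives a path with at most $4qj<m/q$ edges, which contains no long branch. There are two cases. In the first, the path lies in the interior of one long branch. In the second, it meets exactly one vertex $v$ of $H$, and each of $x,y$ lies either in the tree of $v$ or on a branch within $4qj$ edges of its end at $v$. The boundary cycle of the face passes through each branch and each vertex at most once, so \eqref{bdry} follows in both cases.

For each vertex $v$ of $Z$, let $U_v$ be the star of $v$ in $Z'$, shrunk to diameter less than $1/m$. Perturb the maps $\phi$ near the vertices of $Z$ so that they become homeomorphisms, affine on edges. We do this by moving the second and the penultimate vertex of each branch to the same very small distance from the endpoints in both adjacent faces, and spreading the collapsed vertices between them, with one at the corner. Then \eqref{bdry} persists, and the maps of adjacent faces still agree along common branches outside the interiors of the $U_v$.

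Apply Lemma \ref{liptutte} to the barycentric subdivision of each $D$. The resulting maps fit together to a homeomorphism from a subsurface of $X$ onto $|Z'|\setminus\bigcup_v\operatorname{int}U_v$. The complement of the subsurface consists of one open disk around each tree. Identify $U_v$ simplicially with a regular polygon, and extend the homeomorphism over the corresponding disk by Lemma \ref{redraw}, applied to the part of the $1$-skeleton of $T$ in the disk. This defines $\pi$, and (i) and (iii) hold by construction.

For (ii), note that each half of an edge of $T$ was first mapped to a segment in some $P$. This segment meets at most $2\Delta$ triangles of $Z'$ in $P$, and at most $\Delta$ of the sets $U_v$. Each piece inside a set $U_v$ was then replaced by at most $C\Delta$ segments.
\end{proof}

\section{Passing between two scales}\label{scales}

We apply Proposition \ref{draw} in two ways. The first straightens a triangulation that is already fine with respect to a coarse one.

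\begin{proposition}\label{straighten}
Let $Y$ and $T$ be triangulations of a sphere. Suppose that $Y$ has degrees at most $\Delta\lesssim1$, that $T$ has at most $e^\lambda$ edges, and that the triangles of $T$ have $\varrho_Y$-diameter at most $\epsilon\leq\lambda^{-c}$, with $c$ large enough. Then there is a homeomorphism $\pi$ of $|Y|$ that moves points by at most $C$, maps every triangle of $T$ to a set of diameter $\lesssim\epsilon$, and maps every edge of $T$ to a union of at most $C\Delta^2$ segments.
\end{proposition}

\begin{proof}
For each vertex of $Y$, let the island be the union of the triangles of $T$ meeting the closed ball of radius $1/4$ around it. For each edge of $Y$, let the link be the union of the triangles meeting its middle half. This is an $m$-frame with $m=\lfloor1/(10\epsilon)\rfloor$. Every $S_E$ is a single long branch within distance $1/20$ of its edge.

Thus $H$ is isomorphic to the $1$-skeleton of $Y$. This graph is $3$-connected, so by Whitney's uniqueness theorem the faces of $H$ correspond to the triangles of $Y$. The boundary of the region corresponding to a triangle $\sigma$ lies within distance $1/3$ of $\sigma$, and hence in a regular neighborhood of $\sigma$. The complement of this neighborhood is connected and meets an island, so it is disjoint from the region. Now apply Proposition \ref{draw} with $Z=H$, and identify $Z'$ with the barycentric subdivision of $Y$.
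\end{proof}

The second application constructs the coarse triangulation. We use the fact that planar graphs have Assouad--Nagata dimension at most two. This was proved in \cite{BBE} and \cite{JL}, following \cite{FP}.

\begin{theorem}\label{nagata}
For every finite connected planar graph and every $K\geq1$, the vertices can be colored with three colors so that every chain of vertices of one color, with consecutive distances at most $K$, has diameter at most $CK$.
\end{theorem}

\begin{proposition}\label{coarsen}
Let $T$ be a triangulation of $X$ with at most $e^\lambda$ edges. Suppose its triangles have $d$-diameter at most $r/M$, where $M\geq\lambda^c$ and $c$ is large enough. Then $X$ has a triangulation of scale $r$, with an absolute exponent, in whose path metric the triangles of $T$ have diameter $\lesssim1/M$.
\end{proposition}

\begin{proof}
We first construct a frame. Let $Y$ be given by Lemma \ref{exist}. For a triangle $\sigma$ of $Y$, take the union of the triangles of $T$ meeting $\sigma$, and add all edge paths of length at most $k_\sigma$ starting from it. Here $k_\sigma\in[0,M]$ is an integer. We get a connected subcomplex $A_\sigma\supset\sigma$ within $d$-distance $2r$ of $\sigma$.

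We choose the numbers $k_\sigma$ one after another, so that any two of these sets either meet or are at graph distance at least $m$. Only $\lesssim1$ earlier sets are relevant for a given $\sigma$, and each excludes fewer than $m$ values of $k_\sigma$. So this is possible with some $m\leq M$ satisfying $m\gtrsim M$.

Apply Theorem \ref{nagata} to $Y$, and give $A_\sigma$ the color of a chosen vertex of $\sigma$. We take $K\lesssim1$ so large that the chosen vertices of intersecting sets are at graph distance at most $K$. Then the union of the sets of any one color has components of diameter $\lesssim r$. Let the components of the first color be the islands, and those of the second color the links. This is an $m$-frame. The trees and branches representing the graph $H$ of Section \ref{trees} have diameter $\lesssim r$, and a ball of radius $\lesssim r$ meets $\lesssim1$ of them.

We claim that there is $R\lesssim r$ with the following property.
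\begin{equation}\label{sep}
\begin{gathered}
\text{If $d(p,p')=D\geq R$, then $p$ and $p'$ are separated by a cycle of $H$}\\
\text{whose trees and branches are at distance at least $D/4$ from both.}
\end{gathered}
\end{equation}
Let $W$ be the union of the islands and links that meet the set
\[
\{x:0.4D\leq d(p,x)\leq0.6D\}.
\]
A path from $p$ to $p'$ avoiding $W$ would have a subpath of diameter at least $0.2D$ covered by sets of the third color. This is impossible for large $R$. So $W$ contains an edge cycle that is not contractible in $X\setminus\{p,p'\}$. By (A), this cycle does not lie in one link. Cut it into edges of islands and paths that lie in one link and end on islands. Replace each piece by a path in $G$ of diameter $\lesssim r$ with the same endpoints. By (A), the homotopy class in $X\setminus\{p,p'\}$ does not change. The resulting closed walk is homologous to a sum of cycles of $H$, made of the trees and branches that it meets. One of them separates $p$ and $p'$, and \eqref{sep} follows.

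In particular, the components of $X\setminus G$ have diameter at most $R$. Two cycles in different blocks of a plane graph are separated by a Jordan curve that lies in one face, except possibly for one vertex. So if two cycles of $H$ lie in different blocks, their representatives in $X$ are separated by a subcomplex of diameter $\lesssim r$, namely the closure of a component of $X\setminus G$ together with at most one tree. By (B), one of the two cycles has diameter $\lesssim r$. Hence there is $R'\lesssim r$ such that all cycles of diameter larger than $R'$ lie in one block $Z$.

By (B), the cycle in \eqref{sep} has diameter at least $D/(4\lambda)$. It therefore lies in $Z$ if $D>4\lambda R'$. We conclude that the regions of $Z$ have diameter $\lesssim r$. Every region has a branch on its boundary, and every branch borders two regions. So a ball of radius $\lesssim r$ meets $\lesssim1$ regions, and the degrees and face sizes of $Z$ are $\lesssim1$. Proposition \ref{draw} now gives a homeomorphism $\pi:X\to|Z'|$. By part (iii) of that proposition, the triangulation of $X$ defined by $\pi^{-1}$ has scale $r$. Part (i) is the remaining assertion.
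\end{proof}

\section{Tilings by rectangles of equal area}\label{tilings}

Let $\Sigma$ be the surface of a cube of side $1/4$, with its path metric, which we denote by $|z-w|$. It is bi-Lipschitz equivalent to $\sph$ and has diameter less than one. The next result turns a bound for the density of vertices at one scale $\ell$ into a bound for the density of area at smaller scales.

\begin{proposition}\label{spread}
Let $T$ be a triangulation of a sphere $X$ with degrees at most $\Delta\lesssim1$. Let $0<\ell\leq1$ and $N\geq1$. Suppose that a homeomorphism $g:X\to\Sigma$ maps every edge to a union of $\lesssim1$ segments, maps every triangle to a set of diameter at most $\ell$, and maps at most $N$ vertices into any ball of radius $\ell$. Then there are a triangulation $Y$ of $X$ and a homeomorphism $F:X\to\Sigma$ such that
\begin{itemize}
\item[(i)] the degrees of $Y$ are at most $C\Delta$, and $F$ maps every segment of $|Y|$ to a union of at most $C$ segments;
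\item[(ii)] $F$ is $C\ell$-Lipschitz with respect to $\varrho_Y$, and $|F-g|\leq C\ell$;
\item[(iii)] $\varrho_Y\lesssim\varrho_T\lesssim\varrho_Y$;
\item[(iv)] $\area_YF^{-1}(B(z,s))\lesssim1+N(s/\ell)^2$ for all $z\in\Sigma$ and $s>0$.
\end{itemize}
\end{proposition}

It will be important that the constants in (i) are absolute.

We use a standard representation of plane graphs, which goes back to \cite{BSST}; see \cite[Chapter 4]{DETT}. Let $D$ be a triangulated disk with $n$ edges, and let $v_0v_1$ be a boundary edge. The edges have an acyclic orientation with unique source $v_0$ and unique sink $v_1$. We split the outer face into a left part, along $v_0v_1$, and a right part, along the rest of the boundary. Let $y$ be a function on the vertices that increases along every edge, with $y(v_0)=0$ and $y(v_1)=1$. Let $x$ be a function on the faces that increases across every edge from left to right, and equals $0$ and $1$ on the two outer parts. Then the rectangles
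\begin{equation}\label{rect}
R_e=[x(\text{left of }e),\,x(\text{right of }e)]\times[y(\text{tail of }e),\,y(\text{head of }e)]
\end{equation}
tile $[0,1]^2$. To each vertex $v$ corresponds a horizontal segment $I_v$ at height $y(v)$. The rectangles of the edges leaving $v$ stand on $I_v$, and those of the edges entering $v$ hang below it, in their left-to-right order. Faces correspond to vertical segments in the same way.

The equal-area tiling in the next proof is due to Abrams and Kenyon \cite{AK}.

\begin{lemma}\label{equal}
The functions $x$ and $y$ can be chosen so that every $R_e$ has area at least $1/(4n)$, and so that the values at distinct faces, and at distinct vertices, differ by at least $\eta=1/(2n)$.
\end{lemma}

\begin{proof}
Write $y_e$ for the increment of $y$ along $e$, and choose $y$ to maximize $\sum_e\log y_e$. At the maximum, $e\mapsto1/(ny_e)$ is a flow from $v_0$ to $v_1$. Its total value is $\sum_ey_e/(ny_e)=1$. So it is the increment of an admissible function $x$, and all rectangles have area $1/n$. Now order the vertices by the values of $y$, breaking ties arbitrarily. Average $y$ with the function that takes equally spaced values from $0$ to $1$ in this order, and do the same for $x$. Every increment decreases at most by the factor $2$, and the values become $\eta$-separated.
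\end{proof}

\begin{proof}[Proof of Proposition \ref{spread}]
We identify $X$ with $\Sigma$ by $g$, and divide $\Sigma$ into a grid of congruent squares with side between $\ell/8$ and $\ell$.

\emph{Step 1: a refinement of $T$.} Superimpose the grid and the $1$-skeleton of $T$, adding one arc if the union is disconnected. The resulting graph has degrees at most $C\Delta$ and has $\lesssim1$ cells in every triangle of $T$. In each grid square $S$ draw a closed curve parallel and close to $\partial S$, crossing each edge once near each of its ends on $\partial S$. Join to this curve those vertices of $\partial S$ that are not yet joined to it. The curve divides $S$ into a disk $D$ and a collar made of triangles and quadrilaterals.

Subdivide the edges in $D$ into three, triangulate each face in $D$ by a zigzag of diagonals, and subdivide $D$ twice barycentrically. A zigzag adds at most two edges at each corner. So $D$ becomes a triangulated disk with degrees at most $C\Delta$ and with $n\lesssim N$ edges. We have obtained a cell structure $T^*$ of $X$ with $\lesssim1$ cells in every triangle of $T$.

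\emph{Step 2: a new drawing.} Let $S'$ be the square $[0,1]^2$ with a flat cylinder of height one attached along its boundary. Fix a piecewise linear homeomorphism from $S'$ onto a unit square which is linear on the four outer edges. Rescaling gives maps $\Theta:S'\to S$. We redraw the cells of $T^*$ in $S$ on the model $S'$.

Tile $[0,1]^2$ as in Lemma \ref{equal}. Place a vertex $v$ of $D$ at the right endpoint of $I_v$ if it is a boundary vertex, and at the midpoint otherwise. Draw $v_0v_1$ along the bottom, left and top sides of the square, and the other boundary edges along the right side. Draw an interior edge $e$ from $v$ to $w$ as the polygonal arc through the points $(x_e,y(v)+\eta/3)$ and $(x_e,y(w)-\eta/3)$, where $x_e$ is the abscissa of the center of $R_e$. These arcs do not cross, and their cyclic orders at the vertices are those of $D$. So the drawing extends to a homeomorphism $D\to[0,1]^2$.

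On the outer circle of the cylinder, place the corners of $S$ at the corners, and space the other vertices equally along each side. This is consistent with the neighboring squares. Draw the edges that cross the collar as straight arcs of length at most $C$ in the cylinder, and extend over the cells of the collar. We get a homeomorphism $S\to S'$.

\emph{Step 3: the triangulation $Y$.} Declare all corners of the rectangles to be vertices. A rectangle has at most $C\Delta$ vertices on its boundary. Let its sides be $a\geq b$. Choose an interior point whose coordinate in the direction of the long side differs by $\gtrsim a$ from that of each of these vertices, and cone the boundary to this point. Triangulate the cells of the collar by straight arcs joining the two circles. Consecutive vertices on either circle are at distance $\gtrsim1/N$, so these triangles have area $\gtrsim1/N$.

Doing this in all squares gives a decomposition $Y$ of the sphere into triangles, with degrees at most $C\Delta$. Two barycentric subdivisions make it simplicial and do not affect the estimates, so we ignore them. Let $F^0:|Y|\to\Sigma$ be the map that sends every triangle affinely to its model and then applies $\Theta$. It is $C\ell$-Lipschitz, and it maps every segment to at most $C$ segments.

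A rectangle $R_e$ meets only those edges of $D$ that share an endpoint with $e$. Since $R_e$ meets $e$, a face of $D$ meets only the rectangles met by its boundary. Each cell of the collar contains at most $C\Delta$ triangles of $Y$. It follows that $T$ and $Y$ have a common subdivision with $\lesssim1$ triangles in every triangle of either. Applying Lemma \ref{overlay} twice gives a homeomorphism $h:|T|\to|Y|$ with bi-Lipschitz constant $\lesssim1$. It maps each triangle of $T$ into the union of the triangles of $Y$ that meet it. We transfer $Y$ to $X=|T|$ by $h$ and set $F=F^0\circ h$. The new drawing preserves the grid squares, so (i)--(iii) hold.

\emph{Step 4: the area estimate.} Since $\Theta$ is a fixed bi-Lipschitz map up to scaling, it suffices to show that a ball $B$ of radius $s$ in one model $S'$ has a preimage of area $\lesssim1+Ns^2$ in $|Y|$. The triangles of the collar contribute $\lesssim Ns^2$.

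Let $R$ be a rectangle with sides $a\geq b$ that meets $B$. Each of its triangles has extent $\gtrsim a$ in the direction of the long side. So $R$ contributes $\lesssim\min\{1,s/a\}$. If $b>s$, then $R$ contains a square of side $s$ in the concentric ball $3B$, and there are at most $C$ such rectangles. If $b\leq s$, then $|R\cap3B|\geq b\min\{a,s\}$, where $|\cdot|$ denotes Lebesgue measure. Hence
\[
\min\{1,s/a\}\leq\frac{|R\cap3B|}{ab}\lesssim N|R\cap3B|.
\]
Summing over the rectangles proves (iv).
\end{proof}

\section{Random perturbation}\label{random}

We now compare the number of vertices of a fine triangulation in a set with the area of that set in a coarse triangulation.

\begin{proposition}\label{perturb}
Let $Y$ be a triangulated sphere with degrees at most $\Delta\lesssim1$. Let $V\subset|Y|$ be a set with at most $n$ points in every triangle, and let $\mathcal B$ be a family of fewer than $e^\lambda$ Borel sets. Then there is a homeomorphism $\Psi$ of $|Y|$ such that
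\[
\#\{p\in V:\Psi(p)\in B\}\lesssim n(1+\area B)\quad\text{for every }B\in\mathcal B.
\]
Moreover, $\Psi$ has bi-Lipschitz constant $\lesssim1$, moves points by at most $1$, and maps every segment to a union of at most $C\Delta^3$ segments.
\end{proposition}

\begin{proof}
The vertices of the barycentric subdivision of $Y$ are of three types, and the stars of vertices of the same type have disjoint interiors. Identify the star of each vertex $v$ simplicially with a regular polygon inscribed in the unit circle. Let $b_v$ be the barycentric coordinate of $v$. In this chart, consider the map
\[
p\mapsto p+b_v(p)z_v,
\]
where the $z_v$ are independent and uniformly distributed in a disk of radius $\tau$ around the origin. We choose $\tau\gtrsim1$ so small that these maps are $2$-bi-Lipschitz homeomorphisms of the polygons and move points by at most $10^{-3}$ in $|Y|$. They fix the boundaries of the stars. Let $\Psi_i$ be the product of the maps of type $i$, and let $\Psi=\Psi_3\circ\Psi_2\circ\Psi_1$. The assertions in the last sentence of the proposition hold for every choice of the $z_v$.

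Given $p\in|Y|$, choose $v$ with $b_v(p)\geq1/3$, say of type $i$. Then $b_v\geq1/4$ at the point to which $\Psi_i$ is applied. Conditionally on all variables except $z_v$, the image of this point under $\Psi_i$ is uniformly distributed in a disk of radius at least $\tau/4$ in the chart. So the distribution of $\Psi(p)$ has density $\lesssim1$, and it is supported within distance $1$ of $p$. Hence the number $\xi$ of points of $V$ mapped into a given $B$ satisfies $\mathbb E\xi\lesssim n\area B$.

To control the deviation we use the coloring method of \cite{Ja}. Assign each point of $V$ to a triangle $\sigma$ containing it, and write $\xi=\sum_\sigma\xi_\sigma$ accordingly. Then $0\leq\xi_\sigma\leq n$, and $\xi_\sigma$ depends only on the variables $z_v$ with $v$ in a triangle meeting $\sigma$. So the triangles can be divided into $\chi\lesssim1$ classes, in each of which the $\xi_\sigma$ are independent. H\"older's inequality and the estimate $e^t\leq1+2t$ on $[0,1]$ give
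\[
\mathbb E\exp\Big(\frac{\xi}{\chi n}\Big)\leq\prod_\sigma\big(\mathbb Ee^{\xi_\sigma/n}\big)^{1/\chi}\leq\exp\Big(\frac{2\,\mathbb E\xi}{\chi n}\Big).
\]
Thus $\xi\geq2\,\mathbb E\xi+\chi n\lambda$ has probability at most $e^{-\lambda}$. With positive probability this happens for no $B\in\mathcal B$.
\end{proof}

\section{Existence of almost bi-Lipschitz maps}\label{proofs}

Let $L$ be as in \eqref{gauge}, and set $\omega(u)=\sqrt{uL(u)}$. Then $\omega$ is increasing, $\omega(u)/u\to0$, and $\omega(u)/L(u)\to\infty$. Our main results follow from the next theorem.

\begin{theorem}\label{quant}
Suppose $X$ satisfies \eqref{contr} and \eqref{cover} with $2\leq Q<3$. Then there is a homeomorphism $f:X\to\Sigma$ such that, for all small $t>0$,
\begin{align}
d(x,y)\leq t\quad&\Longrightarrow\quad|f(x)-f(y)|\leq t\,e^{C\omega(\log(1/t))},\label{upper}\\
|f(x)-f(y)|\leq t\quad&\Longrightarrow\quad d(x,y)\leq t^{3-Q}e^{C\omega(\log(1/t))}.\label{lower}
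\end{align}
\end{theorem}

\begin{proof}
Choose a large $u_0$, and define
\[
u_{k+1}=u_k+\omega(u_k),\quad r_k=e^{-u_k},\quad\delta_k=r_{k+1}/r_k,\quad\lambda_k=\lambda(r_k).
\]
For $u_0$ large enough we have $u_{k+1}\leq2u_k$, and hence $\lambda_k\leq\lambda_{k+1}\leq\lambda_k^2$. We also have $\delta_k\leq\lambda_k^{-c}$ for each of the exponents $c$ needed below, and $e^{10u_k}<e^{\lambda_k}$. At step $k$ the notation $\lesssim$ refers to $\lambda_k$.

\emph{The triangulations.} Let $c_0$ be the larger of the absolute exponents in Lemma \ref{exist} and Proposition \ref{coarsen}. Fix $K\geq1$. We choose triangulations $T_K,T_{K-1},\dots,T_0$, in this order, so that $T_k$ has scale $r_k$ with exponent $c_0$. The first is given by Lemma \ref{exist}. Given $T_{k+1}$, note that it has at most $e^{10u_k}$ edges by \eqref{cover}. Proposition \ref{coarsen} with $M=\delta_k^{-1}\lambda_{k+1}^{-c_0}$ gives $T_k$, and
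\begin{equation}\label{fine}
\text{the triangles of $T_{k+1}$ have $\varrho_{T_k}$-diameter $\lesssim\delta_k$.}
\end{equation}

\emph{The maps.} We now proceed in the opposite order. For $k=0,\dots,K$ we construct homeomorphisms $g_k:X\to\Sigma$ that satisfy the hypotheses of Proposition \ref{spread} for $T_k$, with parameters $\ell_k$ and $N_k$ independent of $K$. We require that
\begin{equation}\label{complexity}
\text{$g_k$ maps every edge of $T_k$ to at most $\lambda_k^{5c_0+1}$ segments.}
\end{equation}
The triangulation and the map given by that proposition are denoted by $Y_k$ and $F_k$. Because of \eqref{complexity}, the exponents in its conclusions do not depend on $k$.

For $k=0$, draw $T_0$ with straight edges in one face of the cube, and extend the drawing to a homeomorphism $g_0$. Let $\ell_0=1$, and let $N_0$ be an upper bound for the number of vertices of a triangulation of scale $r_0$ and exponent $c_0$.

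Suppose $Y_k$ and $F_k$ have been constructed. The degrees of $Y_k$ are at most $C\lambda_k^{c_0}$. By \eqref{fine} and Proposition \ref{spread} (iii), the triangles of $T_{k+1}$ have $\varrho_{Y_k}$-diameter $\lesssim\delta_k$. Let $\pi$ be given by Proposition \ref{straighten}, and let $V$ be the image under $\pi$ of the vertex set of $T_{k+1}$. The triangles of $Y_k$ have $d$-diameter $\lesssim r_k$, and $\pi$ moves points by at most $C$ in $|Y_k|$. So by \eqref{cover} each of them contains $\lesssim\delta_k^{-Q}$ points of $V$.

We define
\[
g_{k+1}=F_k\circ\Psi\circ\pi,
\]
where $\Psi$ comes from Proposition \ref{perturb}. This map sends every edge of $T_{k+1}$ to at most $C\lambda_k^{5c_0}$ segments, which gives \eqref{complexity}. It sends every triangle to a set of diameter at most
\begin{equation}\label{ell}
\ell_{k+1}=\lambda_k^{c_1}\delta_k\ell_k,
\end{equation}
with $c_1>0$ independent of $k$. Note that $r_{k+1}\leq\ell_{k+1}\leq\ell_k/2$.

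It remains to specify the family $\mathcal B$. We take the preimages under $F_k$ of the balls of radius $2\ell_{k+1}$ centered in a maximal $\ell_{k+1}$-separated subset of $\Sigma$. There are fewer than $e^{\lambda_k}$ of them, and by Proposition \ref{spread} (iv) they have area $\lesssim1+N_k\delta_k^2$. Hence $g_{k+1}$ maps at most
\begin{equation}\label{enn}
N_{k+1}=\lambda_k^{c_2}\big(\delta_k^{-Q}+\delta_k^{2-Q}N_k\big)
\end{equation}
vertices into any ball of radius $\ell_{k+1}$, with $c_2>0$ independent of $k$. This completes the induction. The bounds for the displacements of $\pi$ and $\Psi$, together with Proposition \ref{spread} (ii), give $|F_{k+1}-F_k|\leq C\ell_k$. Therefore
\begin{equation}\label{close}
|F_K-F_k|\leq C\ell_k\quad\text{for all }k\leq K.
\end{equation}

\emph{The size of the parameters.} Since $u_{j+1}\leq2u_j$,
\[
\sum_{j<k}L(u_j)=\sum_{j<k}(u_{j+1}-u_j)\sqrt{L(u_j)/u_j}\leq\sqrt{2L(u_k)}\int_0^{u_k}\frac{du}{\sqrt u}\leq3\omega(u_k).
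\]
By \eqref{enn}, the numbers $n_k=N_kr_k^{Q-2}$ satisfy $n_{k+1}\leq\lambda_k^{c_2}(e^{3\omega(u_k)}+n_k)$. Together with \eqref{ell}, this gives
\begin{equation}\label{size}
\ell_k\leq r_ke^{C\omega(u_k)}\quad\text{and}\quad N_k\leq r_k^{2-Q}e^{C\omega(u_k)}
\end{equation}
for all large $k$.

\emph{The distortion estimates.} Let $k\leq K$. If $d(x,y)\leq r_k$, then $\varrho_{Y_k}(x,y)\lesssim1$. By \eqref{close},
\begin{equation}\label{upk}
d(x,y)\leq r_k\quad\Longrightarrow\quad|F_K(x)-F_K(y)|\lesssim\ell_k.
\end{equation}
Conversely, suppose $|F_K(x)-F_K(y)|<r_k$. Then $|F_k(x)-F_k(y)|\leq C\ell_k$. The preimage under $F_k$ of a shortest path between these two points is an arc from $x$ to $y$. All triangles of $Y_k$ that meet this arc are mapped into one ball of radius $C\ell_k$. By Proposition \ref{spread} (iv) there are $\lesssim N_k$ of them, and each has $d$-diameter $\lesssim r_k$. Hence
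\begin{equation}\label{lowk}
|F_K(x)-F_K(y)|<r_k\quad\Longrightarrow\quad d(x,y)\lesssim r_kN_k.
\end{equation}

Finally, let $f$ be the pointwise limit of the maps $F_K$ along a non-principal ultrafilter. Then $f$ satisfies \eqref{upk} and \eqref{lowk} for all $k$. Given a small $t$, choose $k$ with $r_{k+1}\leq t<r_k$. Then $r_k\leq te^{\omega(u_k)}$ and $u_k\leq\log(1/t)$, so \eqref{upper} and \eqref{lower} follow from \eqref{size}. In particular $f$ is continuous, and it is injective because $Q<3$. By invariance of domain it is a homeomorphism onto $\Sigma$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{fractal}]
Apply Theorem \ref{quant} and recall that $\omega(u)/u\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Theorem \ref{fractal} shows that (iii) implies (i), and (i) clearly implies (ii). Assume (ii), and let $f$ be $\alpha$-bi-H\"older with constant $A$. The image of $B(x,R)$ lies in a spherical cap of radius $AR^\alpha$. For small $R$ the cap is contractible, and its preimage lies within distance $A^{1+\alpha}R^{\alpha^2}$ of $x$. For the remaining $R<1/2$, the ball is a proper subset of $X$ and is therefore contractible in $X$. Moreover, for $r\leq R$ the cap can be covered by at most
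\[
C(A,\alpha)\big(R^\alpha/r^{1/\alpha}\big)^2\leq C(A,\alpha)\,r^{2\alpha-2/\alpha}(R/r)^2
\]
sets whose preimages have diameter less than $r$. Letting $\alpha\to1$ gives \eqref{contr} and \eqref{cover} with $Q=2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{regular}]
The constants $C_\epsilon$ can be chosen independent of $\epsilon$. So $\omega(u)\leq2\sqrt{u\log u}$ for large $u$, and the upper bound for close points follows from \eqref{upper}. If $t=|f(x)-f(y)|$ is small, then \eqref{lower} gives $d(x,y)\leq t^{1/2}$, so $\log(1/t)\leq2\log(1/d(x,y))$. Inserting this in \eqref{lower} gives the lower bound. The remaining pairs are handled by enlarging the constant.
\end{proof}

\begin{proof}[Proof of Corollary \ref{confdim}]
We may assume that $\gamma>0$. Choose an Ahlfors $Q'$-regular metric $d'$ on $X$, QS equivalent to $d$, with $\gamma<3-Q'$. Then $Q'\geq2$. Linear local contractibility is QS invariant, so Theorem \ref{fractal} applies to $d'$. If $d(x,y)\leq d(x,z)$, then $d'(x,y)\leq C_1d'(x,z)$. Hence, for $\alpha<1$ and $\gamma'<3-Q'$,
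\[
|f(x)-f(y)|\leq C_2\,d'(x,z)^\alpha\leq C_3|f(x)-f(z)|^{\alpha\gamma'},
\]
with constants independent of the points. Choose $\alpha$ and $\gamma'$ so that $\alpha\gamma'=\gamma$.
\end{proof}

\section{Concluding remarks}\label{remarks}

Our results do not decide which spheres are bi-Lipschitz equivalent to $\sph$. They show that, within the Bonk--Kleiner class, a criterion has to detect distortion that grows more slowly than every power of the scale. The factor $e^{C\sqrt{u\log u}}$ in Theorem \ref{regular} comes from balancing the number of steps against the term $\delta_k^{-Q}$ in \eqref{enn}, and we do not expect it to be optimal.

\begin{question}
Does Theorem \ref{regular} hold with a power of $u$ in place of $e^{C\sqrt{u\log u}}$?
\end{question}

The rectangles used in Section \ref{tilings} may be very eccentric, so the construction does not give QS maps, even when they exist.

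\begin{question}
Let $X$ be Ahlfors $2$-regular and linearly locally contractible, and let $\alpha<1$. Is there a homeomorphism $X\to\sph$ that is both QS and $\alpha$-bi-H\"older?
\end{question}

The restriction $Q<3$ is needed only to extract a modulus of continuity for the inverse from \eqref{lowk}. Example \ref{rug} suggests the correct general statement.

\begin{question}
Does Theorem \ref{fractal} hold for all $Q\geq2$, with $1/(Q-1)$ in place of $3-Q$?
\end{question}

\end{document}
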